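\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\Sm}{\mathcal S}
\newcommand{\I}{\mathbf I^f_1}
\newcommand{\m}{\mathfrak m}
\newcommand{\df}{\mathfrak d}
\newcommand{\e}{\varepsilon}
\newcommand{\rr}{\varrho}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title[Quasiconvex integrals up to the critical exponent]{Quasiconvex integrals and Riesz potentials\\ up to the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

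\begin{document}

\begin{abstract}
We prove partial gradient continuity for relaxed minimizers of quasiconvex integrals with $(p,q)$-growth whenever $1<p\le q\le np/(n-1)$, endpoint included. The integrand may be singular or degenerate, and the forcing term may be any measure whose linear Riesz potential vanishes uniformly. For $n\ge3$ and $1<p\le n-1$ the bound on $q$ is exact: above it, relaxed minimizers can be nowhere $C^1$.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the partial regularity theory of the multiple integral
\[
\F(w;\Omega):=\int_\Omega F(Dw)\,dx-\int_\Omega w\cdot df,
\]
or, more precisely, of its Lebesgue-Serrin-Marcellini extension \cite{mar}
\begin{equation}\label{ext}
\bar\F(w;\Omega):=\inf\Big\{\liminf_{j\to\infty}\F(w_j;\Omega):\ w_j\in W^{1,q}_{\rm loc}(\Omega,\R^N),\ w_j\rightharpoonup w\text{ in }W^{1,p}(\Omega,\R^N)\Big\}.
\end{equation}
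The set $\Omega\subset\R^n$, $n\ge2$, is open and bounded, $f$ is a finite $\R^N$-valued measure, and $F$ is strictly quasiconvex with $|z|^p\lesssim F(z)\lesssim1+|z|^q$. We ask how large $q$ and how rough $f$ can be if minimizers are to be $C^1$ on an open set of full measure.

We first recall what is known about the exponents. For $p=q$ the theory goes back to Evans \cite{ev} and Acerbi \& Fusco \cite{af}. Duzaar \& Mingione \cite{dm} treated degenerate and singular integrands, and a dimension bound for the singular set was recently obtained in \cite{dkms}. For $p<q$, Fonseca \& Mal\'y \cite{fm} proved lower semicontinuity and a measure representation of \eqref{ext} when $q<np/(n-1)$. At $(p,q)=(n-1,n)$ the measure property can fail (Acerbi \& Dal Maso \cite{ad}), and for $p<n-1$, $q=n$ so can semicontinuity (Mal\'y \cite{maly}). Schmidt \cite{sch} proved partial regularity of relaxed minimizers for $q<p+\min\{2,p\}/(2n)$. The widest range we know of is due to Gmeineder \& Kristensen \cite{gk}, who reach
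\begin{equation}\label{gkr}
q<\min\Big\{\frac{np}{n-1},\,p+1\Big\}
\end{equation}
for smooth nondegenerate integrands and $f=0$.

As for the datum, the natural quantity is the truncated Riesz potential
\[
\I(x,\rr):=\int_0^\rr\frac{|f|(B_t(x))}{t^{n-1}}\,\frac{dt}t .
\]
It governs gradient continuity for the Poisson equation and for the degenerate $p$-Laplace system \cite{km2}. Partial regularity results \cite{km1,by,def,ds} rely instead on the larger potential $\mathbf I^f_{1,m}$, which is built from $L^m$-averages of $f$ with $m>1$. For \eqref{ext}, De Filippis \cite{def} proved partial gradient continuity under uniform decay of $\mathbf I^f_{1,m}$ when $p\ge2$ and $q<p+1/n$. De Filippis \& Stroffolini \cite{ds} did so for singular integrands, when $1<p<2$ and $q/p<1+1/(2n)$. The latter result is our starting point, and we use the same notion of minimality.

\begin{definition}\label{d1}
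A map $u\in W^{1,p}(\Omega,\R^N)$ is a local minimizer of \eqref{ext} if each point of $\Omega$ has a Lipschitz neighborhood $B\Subset\Omega$ such that $\bar\F(u;B)<\infty$ and $\bar\F(u;B)\le\bar\F(u+\varphi;B)$ for all $\varphi\in W^{1,p}(B,\R^N)$ with compact support in $B$.
\end{definition}

The assumptions on $F$ are listed in Section \ref{ass}. They contain a parameter $\mu$, which is $0$ for singular or degenerate integrands, as in \cite{ds}, and $1$ for nondegenerate ones.

\begin{theorem}\label{t1}
Assume \eqref{F1}--\eqref{F3},
\begin{equation}\label{pq}
1<p\le q\le\frac{np}{n-1},
\end{equation}
and
\begin{equation}\label{pot}
\lim_{\rr\to0}\I(x,\rr)=0\qquad\text{locally uniformly in }x\in\Omega .
\end{equation}
If $u$ is a local minimizer of \eqref{ext}, then $Du$ is continuous on an open set $\Omega_u\subset\Omega$ with $|\Omega\setminus\Omega_u|=0$, and $-\dv\partial F(Du)=f$ in $\Omega_u\cap\{\mu+|Du|>0\}$. If $q<np/(n-1)$, then
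\begin{equation}\label{reg}
\Omega_u=\Big\{x_0\in\Omega:\ \liminf_{\rr\to0}\fint_{B_\rr(x_0)}|Du-z|^p\,dx=0\ \text{ for some }z\in\R^{N\times n}\Big\}.
\end{equation}
\end{theorem}

Condition \eqref{pot} is weaker than the one in \cite{def,ds}, since $\I\le c\,\mathbf I^f_{1,m}$. In particular it holds for $f\in L(n,1)$. If $\mu=1$ and $F,f$ are smooth, Schauder theory gives $u\in C^\infty(\Omega_u)$. Thus Theorem \ref{t1} is new already for $f=0$: it removes the bound $q<p+1$ from \eqref{gkr} and adds the endpoint. For the model integrand $|z|^p+\sqrt{1+(\det z)^2}$ it covers every $p>1$ with $n-1\le p\le n$, including $n=3$, $p=2$. The result of \cite{ds} covers this model for $n=2$ and $8/5<p<2$.

Our second result shows that \eqref{pq} is the true threshold when $p\le n-1$.

\begin{theorem}\label{t2}
Let $n\ge3$, $1<p\le n-1$ and $q>np/(n-1)$. For some $N$ there is a smooth integrand satisfying \eqref{F1}--\eqref{F3} with $\mu=1$ such that \eqref{ext}, with $f=0$, has a Lipschitz local minimizer that is not $C^1$ on any open set. If $p<2$, such a minimizer also exists for an integrand satisfying \eqref{F1}--\eqref{F3} with $\mu=0$.
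\end{theorem}

So, for $n\ge3$ and arbitrary $N$, the singular integrals of \cite{ds} enjoy partial regularity \emph{if and only if} $q\le np/(n-1)$. We do not know whether \eqref{pq} is sharp for $p>n-1$, and hence for $n=2$. We also do not treat $p=1$ or integrands unbounded below, both of which are allowed in \cite{gk}.

The proof of Theorem \ref{t1} works with recovery sequences, as in \cite{gk}, and does not use the Euler-Lagrange system of $u$, which may make no sense when $q>p+1$. The endpoint is reached by applying the smoothing operator of \cite{fm} along many small, independently chosen spheres. A Lipschitz truncation, in the spirit of \cite{af,dsv2}, then replaces the recovery sequence by almost minimizers whose gradient is uniformly close to a constant. The error is a small fraction of the energy carried by large deviations of the gradient. This energy decays geometrically, with no contribution from $f$, and this is why the linear potential suffices. For Theorem \ref{t2} we combine point singularities related to cavitation \cite{bm} with thin tubes, inspired by \cite{maly}, that carry their cost out of the domain. The growth of the determinant is lowered by a variant of Zhang's truncation argument \cite{zh}.

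\section{Preliminaries}

\subsection{Notation}
We put $\kappa:=n/(n-1)$ and fix an exponent $s$ with $1<s<\min\{p,\kappa\}$. Balls written without a center are concentric, $(g)_B$ is the average of $g$ over $B$, and $\M$ is the Hardy-Littlewood maximal operator. The space $W^{1,\infty}_0(U)$ consists of the Lipschitz maps vanishing outside $U$. We often omit $dx$. For a differentiable integrand $P$ we write
\[
P_z(\xi):=P(z+\xi)-P(z)-\partial P(z)\cdot\xi .
\]
In Sections \ref{cac}--\ref{rs}, constants depend only on $n,N,p,q,F$ and on a bound $M$ for $|z|$, unless a further dependence is shown.

\subsection{Tools for $p$-Laplacian type problems}
For $a,t\ge0$ let
\[
H_a(t):=(a+t)^{p-2}t^2,\qquad h_a(t):=(a+t)^{p-2}t,\qquad V(z):=|z|^{(p-2)/2}z .
\]
Both $H_a$ and $h_a$ are increasing, $H_a(kt)/H_a(t)$ lies between $k^p$ and $k^2$, and $|V(z_1)-V(z_2)|^2\approx H_{|z_1|}(|z_1-z_2|)$. Young's inequality reads $h_a(t)t'\le\e H_a(t')+c_\e H_a(t)$, and it also holds with $\e$ and $c_\e$ interchanged. If $|\partial^2P|\le c(\mu+|\cdot|)^{p-2}$ on the segment $[z,z+\xi]$, then
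\begin{equation}\label{tay}
|P_z(\xi)|\le cH_{\mu+|z|}(|\xi|),\qquad|\partial P(z+\xi)-\partial P(z)|\le ch_{\mu+|z|}(|\xi|).
\end{equation}
The functions $H_a^{1/s}$ and $t\mapsto H_a(t^{1/s})$ are comparable to convex functions, uniformly in $a$. Hence, for $g\ge0$ and any probability measure,
\begin{equation}\label{jen}
H_a\Big(\int g\Big)\le c\Big(\int H_a(g)^{1/s}\Big)^s,\qquad H_a\Big(\Big(\int g^s\Big)^{1/s}\Big)\le c\int H_a(g).
\end{equation}
Apply the first inequality to $|w(x)-(w)_{B_r}|\le c\int_{B_r}|Dw(y)||x-y|^{1-n}dy$. Since $s<\kappa$, we get
\begin{equation}\label{sp}
\fint_{B_r}H_a\Big(\frac{|w-(w)_{B_r}|}r\Big)\le c\Big(\fint_{B_r}H_a(|Dw|)^{1/s}\Big)^s .
\end{equation}
We also use two known results.
\begin{itemize}
\item \emph{Lipschitz truncation} (see \cite{dsv2}). If $B$ is a ball, $\varphi\in W^{1,1}_0(B)$ and $t>0$, there is $\varphi_t\in W_0^{1,\infty}(B)$ with $|D\varphi_t|\le ct$ and $D\varphi_t=D\varphi$ a.e.\ outside $\{\M|D\varphi|>t\}$.
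\item \emph{Uhlenbeck's estimate} (see \cite{dsv1}). There is $\alpha_0>0$ such that every $p$-harmonic map $\psi$ on $B_r$ satisfies, for $0<\tau<1$,
\begin{equation}\label{uhl}
\fint_{B_{\tau r}}|V(D\psi)-(V(D\psi))_{B_{\tau r}}|^2\le c\tau^{\alpha_0}\fint_{B_r}|V(D\psi)-(V(D\psi))_{B_r}|^2 .
\end{equation}
\end{itemize}

\subsection{Structural assumptions}\label{ass}
Let $\mu\in\{0,1\}$ and $\lambda,\Lambda>0$. We assume that $F\in C^1(\R^{N\times n})$ and that
\begin{gather}
\Lambda^{-1}|z|^p\le F(z)\le\Lambda(1+|z|^q),\label{F1}\\
\int_{B_1}[F(z+D\varphi)-F(z)]\ge\lambda\int_{B_1}H_{\mu+|z|}(|D\varphi|)\label{F2}
\end{gather}
for all $z$ and all $\varphi\in C_c^\infty(B_1,\R^N)$, and hence for all $\varphi\in W_0^{1,\infty}(B_1)$. Moreover,
\begin{equation}\label{F3}
\begin{cases}
F\in C^2(\R^{N\times n})&\text{if }\mu=1,\\
F\in C^2(\R^{N\times n}\setminus\{0\}),\quad\displaystyle\lim_{z\to0}|z|^{2-p}\big|\partial^2F(z)-\partial^2(|z|^p/p)\big|=0&\text{if }\mu=0 .
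\end{cases}
\end{equation}
The factor $1/p$ is only a normalization, as $\F$ may be multiplied by a positive constant.

Let $|z|\le M$ and $a:=\mu+|z|$. Using \eqref{tay} for $|\xi|\le1$ and \eqref{F1} for $|\xi|>1$, we find
\begin{equation}\label{rem}
-cH_a(|\xi|)\le F_z(\xi)\le c\,\mathfrak K(H_a(|\xi|)),\qquad\mathfrak K(t):=t+t^{q/p}.
\end{equation}
Under \eqref{pq} we have $\mathfrak K(t)\le2(t+t^\kappa)$. If $a>0$, the form $a^{2-p}\partial^2F(z)$ is bounded by $c$ and, by \eqref{F2}, satisfies the Legendre-Hadamard condition with constant $2\lambda$. Finally, for every $\omega>0$ there is $\e_0=\e_0(\omega,M)\in(0,1/2)$ such that
\begin{equation}\label{uc}
|\partial^2F(z+\xi)-\partial^2F(z)|\le\omega a^{p-2}\qquad\text{if }a>0,\ |\xi|\le\e_0a .
\end{equation}
This follows from the limit in \eqref{F3} when $a$ is small, and from uniform continuity otherwise.

We extend $f$ by zero. For a ball $B\Subset\Omega$ of radius $r$ we set $\m(B):=\sup_{x\in B}\I(x,4r)$. This quantity is monotone in $B$. By \eqref{pot} it is finite, and it tends to zero as $B$ shrinks to a point. The bound $|\varphi(y)|\le c\int|D\varphi(x)||x-y|^{1-n}dx$ and Fubini's theorem give
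\begin{equation}\label{fb}
\int|\varphi|\,d|f|\le c\,\m(B)\int_B|D\varphi|\qquad\text{for }\varphi\in W_0^{1,\infty}(B).
\end{equation}
So the term $\int w\cdot df$ extends continuously to $W^{1,1}$ on Lipschitz sets compactly contained in $\Omega$, and it is understood in this sense.

\subsection{On the Lebesgue-Serrin-Marcellini extension}
For a Lipschitz map $v$ and an open set $U$, define the deficit
\[
\df(v;U):=\sup\{\F(v;U)-\F(v+\varphi;U):\ \varphi\in W_0^{1,\infty}(U)\}\ge0 .
\]
It is monotone in $U$ and superadditive on disjoint sets. We call $\{u_j\}$ a \emph{minimizing sequence for $u$} on a ball $B_*$ if the $u_j$ are Lipschitz on $B_*$, $u_j\rightharpoonup u$ in $W^{1,p}(B_*)$, and $\df(u_j;B_*)\to0$.

\begin{lemma}\label{seq}
Let $u$ and $B$ be as in Definition \ref{d1}. Then $u$ has a minimizing sequence on every ball $B_*\Subset B$.
\end{lemma}
\begin{proof}
By coercivity and a diagonal argument, there are $u_j\in W^{1,q}_{\rm loc}(B)$ with $u_j\rightharpoonup u$ and $\F(u_j;B)\to\bar\F(u;B)$. Take $\chi\in C_c^\infty(B)$ equal to $1$ near $\bar B_*$, and replace $u_j$ by $u_j+\chi(\tilde u_j-u_j)$, where $\tilde u_j$ is a mollification of $u_j$. By \eqref{F1}, both convergences persist if the mollification is fine enough.

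Suppose that, along a subsequence, $\F(u_j+\varphi_j;B)\le\F(u_j;B)-\delta$ with $\varphi_j\in W^{1,\infty}_0(B_*)$ and $\delta>0$. By \eqref{F1} and \eqref{fb}, $\{\varphi_j\}$ is bounded in $W_0^{1,p}(B_*)$. A weak limit point $\varphi$ then satisfies $\bar\F(u+\varphi;B)\le\bar\F(u;B)-\delta$, a contradiction.
\end{proof}

\section{Caccioppoli inequality and Lipschitz replacement}\label{cac}

The assumptions of Theorem \ref{t1} are in force until the end of Section \ref{rs}. In this section $|z|\le M$, $H:=H_{\mu+|z|}$ and $h:=h_{\mu+|z|}$. The map $v$ is Lipschitz, $\ell$ is affine with $D\ell=z$, and $w:=v-\ell$. In each statement, $\eta>0$ is a number such that $\m(B)\le h(\eta)$, where $B$ is the largest ball involved.

\subsection{Smoothing away from a closed set}
Let $\Sigma$ be closed and $d:=\dist(\cdot,\Sigma)$. Following \cite{fm}, set
\[
\Sm_\Sigma g(x):=\fint_{B_1(0)}g\big(x+\tfrac12d(x)y\big)\,dy .
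\]
The map $\Sm_\Sigma w$ is Lipschitz and equals $w$ on $\Sigma$. Almost everywhere off $\Sigma$,
\begin{equation}\label{ds}
D\Sm_\Sigma w(x)=\fint_{B_1(0)}Dw\big(x+\tfrac12d(x)y\big)\big(\mathrm{Id}+\tfrac12y\otimes Dd(x)\big)\,dy,\qquad|D\Sm_\Sigma w|\le2\Sm_\Sigma|Dw| .
\end{equation}

\begin{lemma}\label{sph}
Let $g\ge0$, $r>0$ and $e:=r^{-n}\int_{\R^n}H(g)<\infty$. There is $t\in(2r,3r)$ such that the sphere $\Gamma:=\partial B_t$ satisfies
\[
\int_{B_{6r}}H(\Sm_\Gamma g)^\kappa\le cr^ne^\kappa,\qquad\text{and hence}\qquad\int_{B_{6r}}\mathfrak K(H(\Sm_\Gamma g))\le cr^n(e+e^\kappa).
\]
\end{lemma}
\begin{proof}
Let $G:=[\M(H(g)^{1/s})]^s$. By the maximal theorem, we can choose $t$ so that $b:=\int_\Gamma G\,d\mathcal H^{n-1}\le cr^{n-1}e$. Let $x\in B_{6r}$ have distance $d\in(0,4r]$ from $\Gamma$, with nearest point $x'$. For $y\in\Gamma\cap B_d(x')$ we have $B_{d/2}(x)\subset B_{3d}(y)$, so \eqref{jen} gives $H(\Sm_\Gamma g(x))\le cG(y)$. Taking $y=x'$, or averaging in $y$, we get
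\[
H(\Sm_\Gamma g(x))\le c\min\{G(x'),\,bd^{1-n}\}.
\]
Since $(n-1)\kappa=n$, integration in polar coordinates yields
\[
\int_{B_{6r}}H(\Sm_\Gamma g)^\kappa\le c\int_\Gamma\int_0^\infty\min\{G,b\tau^{1-n}\}^\kappa\,d\tau\,d\mathcal H^{n-1}=c\,b^{\frac1{n-1}}\int_\Gamma G\,d\mathcal H^{n-1}=cb^\kappa .
\]
This is the first bound. The second follows by H\"older's inequality.
\end{proof}

\subsection{Caccioppoli inequality}

\begin{lemma}\label{test}
Let $U\Subset B$ be open, and let $E\in W_0^{1,\infty}(B)$ equal $w$ on $\partial U$. Then
\[
\int_UH(|Dw|)\le c\int_B\mathfrak K(H(|DE|))+c|B|H(\eta)+c\,\df(v;B).
\]
\end{lemma}
\begin{proof}
Let $\psi:=w$ in $U$ and $\psi:=E$ outside $U$. Then $\psi\in W_0^{1,\infty}(B)$ and $E-\psi\in W_0^{1,\infty}(U)$. We use \eqref{F2} for $\psi$, and then compare $v$ with $v+E-\psi$. By \eqref{fb},
\[
\lambda\int_BH(|D\psi|)\le\int_BF_z(D\psi)\le\int_BF_z(DE)+ch(\eta)\int_B(|DE|+|D\psi|)+\df(v;B).
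\]
Now use \eqref{rem} and Young's inequality, and reabsorb the term containing $D\psi$.
\end{proof}

In the next inequality the superlinear power acts only on local averages. This is what we need at $q=\kappa p$.

\begin{lemma}\label{loc}
Let $0<\delta\le r/16$ and $r\le\rr\le2r-8\delta$. Let $\{x_i\}$ be a maximal $\delta$-separated subset of $\partial B_\rr$, and put $e_i:=\fint_{B_{8\delta}(x_i)}H(|Dw|+|w|/\delta)$. Then
\begin{equation}\label{c1}
\int_{B_\rr}H(|Dw|)\le c\delta^n\sum_i(e_i+e_i^\kappa)+cr^nH(\eta)+c\,\df(v;B_{2r}).
\end{equation}
Consequently, with $e:=\fint_{B_{2r}}H(|Dw|)$,
\begin{equation}\label{c2}
\fint_{B_r}H(|Dw|)\le\frac e4+ce^\kappa+c\Big(\fint_{B_{2r}}H(|Dw|)^{1/s}\Big)^s+cH(\eta)+\frac c{r^n}\df(v;B_{2r}).
\end{equation}
\end{lemma}
\begin{proof}
Let $g_i:=(|Dw|+|w|/\delta)1_{B_{8\delta}(x_i)}$. Lemma \ref{sph} provides spheres $\Gamma_i=\partial B_{t_i}(x_i)$ for $g_i$, with $t_i\in(2\delta,3\delta)$. Put $\Sigma:=\bigcup\Gamma_i$ and $U:=B_\rr\cup\bigcup B_{t_i}(x_i)$. The small balls cover $\partial B_\rr$, so $\partial U\subset\Sigma$.

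Let $\chi$ equal $1$ within distance $3\delta$ of $\partial B_\rr$ and vanish beyond distance $4\delta$, with $0\le\chi\le1$ and $|D\chi|\le1/\delta$. Set $E:=\chi\Sm_\Sigma w$. A point $x\in\operatorname{supp}\chi$ is within $5\delta$ of some center, and so within $3\delta$ of $\Sigma$. If $\Gamma_i$ is a sphere nearest to $x$, then $x\in B_{6\delta}(x_i)$ and $|DE(x)|\le2\Sm_{\Gamma_i}g_i(x)$. Lemmas \ref{sph} and \ref{test} now give \eqref{c1}.

For \eqref{c2} we may assume $(w)_{B_{2r}}=0$. Let $\delta=r/(16J)$ and split $B_{2r}\setminus B_r$ into $J$ annuli of width $16\delta$. One of them carries at most $1/J$ of $\int_{B_{2r}}H(|Dw|)$; let $\rr$ be its middle radius. The balls $B_{8\delta}(x_i)$ have bounded overlap. Hence, with $e_0:=\fint_{B_{2r}}H(|w|/r)$,
\[
(\delta/r)^n\sum_i(e_i+e_i^\kappa)\le ce/J+c(J)\,[e_0+(e+e_0)^\kappa].
\]
Fix $J$ large and use \eqref{sp}, which also gives $e_0\le ce$.
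\end{proof}

\subsection{Lipschitz replacement}
We measure large deviations of the gradient by the tail
\[
\T(w,t;B):=\fint_BH(|Dw|)1_{\{|Dw|>t\}} .
\]
The following lemma is a truncated form of Gehring's argument.

\begin{lemma}\label{tail}
There are $K\ge2$ and $\e_1\in(0,1)$ with the following property. If $J\in\mathbb N$, $K^{2J}\eta\le\e_1$ and $\fint_{B_{2r}}H(|Dw|)\le H(\eta)$, then
\[
\T(w,K^{2J}\eta;B_r)\le\frac cJ\T(w,\eta;B_{2r})+\frac c{r^n}\df(v;B_{2r}).
\]
\end{lemma}
\begin{proof}
Let $K\eta\le t\le\e_1$ and $\Theta:=H(t)\ge KH(\eta)$. Take $K>100^n$. Then the average of $H(|Dw|)$ on $B_\rr(x)$ is less than $\Theta$ whenever $x\in B_r$ and $r/50\le\rr\le r$. So almost every $x\in B_r\cap\{|Dw|>t\}$ has a largest radius $\rr_x<r/50$ at which this average equals $\Theta$. Vitali's lemma selects such balls $B_i$, with the $2B_i$ disjoint and the $10B_i$ covering almost all of this set. Thus
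\[
\int_{B_r\cap\{|Dw|>t\}}H(|Dw|)\le c\Theta\sum_i|B_i| .
\]
Apply \eqref{c2} on $B_i\subset2B_i$, where $e\le\Theta$. Split the integral of $H(|Dw|)^{1/s}$ over the sets $\{|Dw|\le t/K\}$, $A_t:=\{t/K<|Dw|\le Kt\}$ and $\{|Dw|>Kt\}$. On the last one, $H^{1/s}\le(K\Theta)^{1/s-1}H$. We obtain
\[
\Theta\le\Big(\frac14+c\Theta^{\kappa-1}+\frac cK+cK^{1-s}\Big)\Theta+c\fint_{2B_i}H(|Dw|)1_{A_t}+\frac{c\,\df(v;2B_i)}{|B_i|}.
\]
The first term is reabsorbed if $K$ is large and $\e_1$ is small. Summing in $i$ gives
\[
\int_{B_r\cap\{|Dw|>t\}}H(|Dw|)\le c\int_{B_{2r}\cap A_t}H(|Dw|)+c\,\df(v;B_{2r}).
\]
Finally, average over $t=K^{2k-1}\eta$, $k=1,\dots,J$. The corresponding sets $A_t$ are disjoint subsets of $\{|Dw|>\eta\}$.
\end{proof}

\begin{proposition}\label{rep}
For every $\sigma\in(0,1)$ there is $L=L(\sigma)\ge1$ with the following property. If $L\eta\le\e_1$ and $\fint_{B_{8r}}H(|Dw|)\le H(\eta)$, then there is a Lipschitz map $\hat w$ on $B_r$ with $|D\hat w|\le L\eta$ and
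\[
\fint_{B_r}H(|Dw-D\hat w|)+\frac{\df(\ell+\hat w;B_r)}{r^n}\le\sigma\T(w,\eta;B_{8r})+\frac c{r^n}\df(v;B_{8r}).
\]
\end{proposition}
\begin{proof}
Let $t:=K^{2J}\eta$, $\T:=\T(w,t;B_{4r})$, $g:=|Dw|1_{B_{4r}}$, and consider the open set $A:=\{\M(H(g))>2H(t)\}$. The weak type estimate gives
\begin{equation}\label{bad}
\int_A[H(t)+H(g)]\le cr^n\T .
\end{equation}
We have $\T\le2^nH(\eta)\le2^nK^{-2J}H(t)$. Thus $\T\le c$, and $|A|<|B_r|$ if $J$ is large. Let $\Gamma=\partial B_\rr$, $\rr\in(2r,3r)$, be given by Lemma \ref{sph} for $g1_A$. Put $\Sigma:=\Gamma\cup(\R^n\setminus A)$ and $\hat w:=\Sm_\Sigma w$ on $B_\rr$. Then $\hat w-w\in W_0^{1,\infty}(B_\rr)$.

Outside $A$ we have $D\hat w=Dw$ and $|Dw|\le2t$ almost everywhere. Let $x\in A\cap B_\rr$ and $d:=\dist(x,\Sigma)$. If $d=|x-y|$ for some $y\notin A$, then $B_{d/2}(x)\subset B_{2d}(y)$, and so $|D\hat w(x)|\le ct$. This is always the case for $x\in B_r$, because $|A|<|B_r|$. Otherwise $d=\dist(x,\Gamma)$ and $|D\hat w(x)|\le2\Sm_\Gamma(g1_A)(x)$. By \eqref{bad} and Lemma \ref{sph},
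\[
\int_{A\cap B_\rr}\big[H(t)+H(|Dw|)+\mathfrak K(H(|D\hat w|))\big]\le cr^n\T .
\]
This bounds $\int_{B_r}H(|Dw-D\hat w|)$. Together with both inequalities in \eqref{rem}, with \eqref{fb} and with Young's inequality, it also gives $\F(\ell+\hat w;B_\rr)\le\F(v;B_\rr)+cr^n\T$. Every competitor for $\ell+\hat w$ in $B_r$ extends to a competitor for $v$ in $B_\rr$. Hence $\df(\ell+\hat w;B_r)\le cr^n\T+\df(v;B_\rr)$. We conclude by Lemma \ref{tail}, taking $J\ge c/\sigma$ and $L:=cK^{2J}$.
\end{proof}

\section{The nonsingular regime}

For a ball $B$ let $\E(\psi;B):=\inf_\xi(\fint_B|D\psi-\xi|^s)^{1/s}$. We start with a perturbative version of the potential estimates of \cite{dm2}.

\begin{lemma}\label{lin}
Let $\mathcal A$ be a constant form satisfying the Legendre-Hadamard condition. There are $\omega>0$, $\tau\in(0,1/2]$ and $c$, depending only on $n,N,s$ and the ellipticity bounds of $\mathcal A$, with the following property. Let $\mathbf a(\xi)=\mathcal A\xi+\mathbf r(\xi)$, where $\mathbf r$ is $\omega$-Lipschitz. If $\psi\in W^{1,2}(B_r)$ solves $-\dv\mathbf a(D\psi)=f$, then
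\begin{align}
\E(\psi;B_{\tau r})&\le8^{-n-1}\E(\psi;B_r)+cr^{1-n}|f|(B_r),\label{l1}\\
\|D\psi\|_{L^\infty(B_{r/2})}&\le c\Big(\fint_{B_r}|D\psi|^s\Big)^{1/s}+c\,\m(B_r).\label{l2}
\end{align}
Solutions with gradients bounded in $L^s(B_r)$ have equicontinuous gradients on $B_{r/2}$.
\end{lemma}
\begin{proof}
Let $\xi$ realize $\E(\psi;B_r)$. Using the fundamental solution, solve
\[
-\dv\mathcal AD\psi_0=\dv\big([\mathbf r(D\psi)-\mathbf r(\xi)]1_{B_r}\big)+1_{B_r}f\qquad\text{in }\R^n .
\]
The Calder\'on-Zygmund theorem and the bound $s<\kappa$ give
\[
\Big(\fint_{B_r}|D\psi_0|^s\Big)^{1/s}\le c\omega\E(\psi;B_r)+cr^{1-n}|f|(B_r).
\]
The map $\psi-\psi_0$ is $\mathcal A$-harmonic in $B_r$, so $\E(\psi-\psi_0;B_{\tau r})\le c\tau\E(\psi-\psi_0;B_r)$. Choosing first $\tau$ and then $\omega$ small proves \eqref{l1}.

For $x\in B_{r/2}$ let $r_k:=\tau^kr/2$ and $\E_k:=\E(\psi;B_{r_k}(x))$. By \eqref{l1} and \eqref{pot}, $\E_k\to0$ uniformly, and $\sum_{i\ge k}\E_i\le2\E_k+c\I(x,2r_k)$. Consecutive averages of $D\psi$ differ by at most $c\E_k$. So the averages converge uniformly in $x$ and over bounded families of solutions. This proves the remaining claims.
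\end{proof}

\begin{proposition}\label{ns}
There is $\e_2=\e_2(M)>0$ with the following property. Let $\{u_j\}$ be a minimizing sequence for $u$ on $B_R$, let $|z|\le M$ and $a:=\mu+|z|>0$. Suppose that, for some $0<\beta\le\e_2a$,
\[
\limsup_j\fint_{B_R}H_a(|Du_j-z|)\le H_a(\beta),\qquad\m(B_R)\le h_a(\beta).
\]
Then, in $B_{R/32}$, $Du$ is continuous, $|Du-z|\le c\beta$ and $-\dv\partial F(Du)=f$.
\end{proposition}
\begin{proof}
We replace $u_j,z,F,f$ by $u_j/a$, $z/a$, $a^{-p}F(a\,\cdot)$, $a^{1-p}f$. Since $H_a(at)=a^pH_1(t)$, this reduces matters to $a=1$ and $H=H_1$. Proposition \ref{rep} remains valid with $\e_1/(M+1)$ in place of $\e_1$.

Let $\mathcal A:=\partial^2F(z)$. Take $\omega\le\lambda$ and $\tau$ from Lemma \ref{lin}, and $\e_0$ from \eqref{uc}. With $\Pi$ the projection onto $\{|\xi|\le\e_0\}$, define
\[
\mathbf a(\xi):=\mathcal A\xi+\big[\partial F(z+\Pi\xi)-\partial F(z)-\mathcal A\Pi\xi\big].
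\]
Lemma \ref{lin} applies to $\mathbf a$. By Plancherel's theorem, $-\dv\mathbf a(D\,\cdot)$ is strongly monotone on each Dirichlet class in $W^{1,2}$, so the Dirichlet problem is solvable.

Put $\theta:=\tau/8$. We shall fix $\sigma$, then $L=L(\sigma)$, then a large number $K_0$. We set $\eta:=K_0\beta$ and finally take $\e_2$ so small that $2L\eta\le\min\{\e_0,\e_1/(M+1)\}$. The constants $c$ below do not depend on $\sigma,L,K_0$. Let $w_j(x):=u_j(x)-zx$ and $w(x):=u(x)-zx$. For a ball $B\subset B_R$, denote by $\mathcal H(B)$, $\T(B)$, $\E(B)$ the upper limits in $j$ of $\fint_BH(|Dw_j|)$, $\T(w_j,\eta;B)$, $\E(w_j;B)$. Set
\[
X(B):=|(Dw)_B|+\E(B)+\T(B)^{1/2}+\beta .
\]

\emph{Step 1: comparison with exact solutions.} Let $B_{8r}\subset B_R$ have any center, and assume $\mathcal H(B_{8r})<H(\eta)$. For large $j$, Proposition \ref{rep} gives maps $\hat w_j$ on $B_r$ with $|D\hat w_j|\le t:=L\eta$. Let $\df_j$ be their deficits, and put
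\[
\mathcal R_j(\varphi):=\int\varphi\cdot df-\int_{B_r}\mathbf a(D\hat w_j)\cdot D\varphi .
\]
If $\varphi\in W_0^{1,\infty}(B_r)$ and $|D\varphi|\le t$, Taylor's formula gives
\begin{equation}\label{res}
\mathcal R_j(\varphi)\le c\int|D\varphi|^2+\df_j .
\end{equation}
An arbitrary $\varphi\in W_0^{1,2}(B_r)$ has a Lipschitz truncation $\tilde\varphi$ with $|D\tilde\varphi|\le t$ and $t^2|\{D\tilde\varphi\ne D\varphi\}|\le c\int|D\varphi|^2$. Then $\int|D\tilde\varphi|^2\le c\int|D\varphi|^2$ and, by \eqref{fb},
\[
|\mathcal R_j(\varphi-\tilde\varphi)|\le ct\int|D\varphi-D\tilde\varphi|\le c\int|D\varphi|^2 .
\]
So \eqref{res} holds on all of $W_0^{1,2}(B_r)$. Optimizing over multiples of $\varphi$ gives $|\mathcal R_j(\varphi)|\le c\,\df_j^{1/2}\|D\varphi\|_{L^2}$.

Let $\psi_j\in\hat w_j+W_0^{1,2}(B_r)$ solve $-\dv\mathbf a(D\psi_j)=f$. By monotonicity, $\int|D\psi_j-D\hat w_j|^2\le c\,\df_j$. Therefore
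\begin{equation}\label{cmp}
\limsup_j\fint_{B_r}\big[H(|Dw_j-D\hat w_j|)+|D\hat w_j-D\psi_j|^2\big]\le c\sigma\T(B_{8r}).
\end{equation}
Since $\T(B_{8r})\le c$, inequality \eqref{jen} yields
\begin{equation}\label{cmps}
\limsup_j\Big(\fint_{B_r}|Dw_j-D\psi_j|^s\Big)^{1/s}\le c\,\T(B_{8r})^{1/2}.
\end{equation}
By \eqref{l2}, it follows that $\limsup_j\|D\psi_j\|_{L^\infty(B_{r/2})}\le c_1X(B_{8r})$ for some constant $c_1$.

\emph{Step 2: decay at one scale.} Write $\rr=8r$ and assume
\begin{equation}\label{ind}
\mathcal H(B_\rr)<H(\eta),\qquad c_1X(B_\rr)<\eta/2 .
\end{equation}
For large $j$, on $B_{r/2}$ we have $|D\hat w_j-D\psi_j|\le1$, and $|Dw_j|\le2|Dw_j-D\psi_j|$ wherever $|Dw_j|>\eta$. So \eqref{cmp} gives $\T(B_{\theta\rr})\le c\sigma\T(B_\rr)$. We fix $\sigma$ so that this factor is at most $1/4$. Using also \eqref{l1} and \eqref{cmps}, we obtain
\begin{equation}\label{dec}
\begin{gathered}
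\T(B_{\theta\rr})\le\tfrac14\T(B_\rr),\qquad\mathcal H(B_{\theta\rr})\le cX(B_\rr)^2,\\
\E(B_{\theta\rr})\le\tfrac12\E(B_\rr)+c\,\T(B_\rr)^{1/2}+c\rr^{1-n}|f|(B_\rr).
\end{gathered}
\end{equation}

\emph{Step 3: iteration.} Let $x\in B_{R/2}$, and let the index $k$ refer to the ball $B_{\theta^kR/2}(x)$. By assumption and \eqref{jen}, $\mathcal H_0\le c\beta^2$ and $X_0\le c\beta$. Suppose that \eqref{ind} holds for the indices $0,\dots,k$. Then \eqref{dec} gives $\T_i\le c4^{-i}\beta^2$ for $i\le k+1$, and
\[
\sum_{i\le k+1}\E_i\le2\E_0+c\beta+c\I(x,R)\le c\beta .
\]
This sum also controls the drift of the averages of $Dw$. Hence $X_{k+1}\le c\beta$ and $\mathcal H_{k+1}\le c\beta^2$, with $c$ independent of $k$ and $K_0$. If $K_0$ is large, \eqref{ind} therefore holds for every $k$.

Covering $B_{R/2}$ by $c\theta^{-kn}$ balls of generation $k$, we find $\T(B_{R/2})\le c4^{-k}\beta^2$ for all $k$. So $\T(B_{R/2})=0$. Now apply Step 1 with $B_{8r}=B_{R/2}$. By \eqref{cmps} and Lemma \ref{lin}, $D\psi_j\to Dw$ uniformly on $B_{R/32}$. Thus $Dw$ is continuous there, $|Dw|\le c_1X(B_{R/2})\le\min\{c\beta,\e_0\}$, and $-\dv\mathbf a(Dw)=f$. This is the claimed system.
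\end{proof}

\section{The singular regime}

In this section $\mu=0$ and $M=1$; the argument covers $p\ge2$ as well. Let $\{u_j\}$ be a minimizing sequence for $u$. Passing to a subsequence, we assume that $V(Du_j)$ converges weakly in $L^2$. For each ball $B$ define $z_B$ by $V(z_B)=\lim_j(V(Du_j))_B$, and put
\[
\Phi(B):=\limsup_j\fint_B|V(Du_j)-V(z_B)|^2,\qquad\mathcal C(B):=\limsup_j\fint_B|Du_j|^p=\Phi(B)+|z_B|^p .
\]

\begin{lemma}\label{sdec}
There is $\theta\in(0,1/16)$ such that for every $\gamma>0$ there is $\e_3>0$ with the following property. If $0<\eta\le\e_3$, $\mathcal C(B_\rr)<\eta^p$ and $\m(B_\rr)\le\e_3\eta^{p-1}$, then
\[
\Phi(B_{\theta\rr})\le\tfrac14\Phi(B_\rr)+\gamma\eta^p .
\]
\end{lemma}
\begin{proof}
Let $r:=\rr/8$, $J\in\mathbb N$ and $\sigma:=1/J$. For small $\e_3$ and large $j$, Proposition \ref{rep} with $z=0$ gives a map $\hat w$ with
\[
|D\hat w|\le L\eta,\qquad\fint_{B_r}|Du_j-D\hat w|^p+r^{-n}\df(\hat w;B_r)\le2\sigma\eta^p .
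\]
Let $\psi\in\hat w+W_0^{1,p}(B_r)$ be $p$-harmonic, and let $\varphi:=\psi-\hat w$. Then $\int(\M|D\varphi|)^p\le c\eta^pr^n$. So one of the levels $t=2^iL\eta$, $1\le i\le J$, satisfies $t^p|\{\M|D\varphi|>t\}|\le c\sigma\eta^pr^n$. For the corresponding truncation,
\[
\fint_{B_r}|D\hat w+D\varphi_t|^p\le\fint_{B_r}|D\psi|^p+c\sigma\eta^p,\qquad\fint_{B_r}|D\varphi_t|^p\le c\eta^p .
\]
By \eqref{F3}, we can take $\e_3\le\sigma$ so small that $|F_0(\xi)-|\xi|^p/p|\le\sigma|\xi|^p$ for $|\xi|\le c2^JL\e_3$. Compare $\hat w$ with $\hat w+\varphi_t$ and use \eqref{fb}. Since $\psi$ is $p$-harmonic, we get
\[
\fint_{B_r}|V(D\hat w)-V(D\psi)|^2\le c\fint_{B_r}\big(|D\hat w|^p-|D\psi|^p\big)\le c\sigma\eta^p .
\]
Hence $\fint_{B_r}|V(Du_j)-V(D\psi)|^2\le c\sigma^{\min\{1,2/p\}}\eta^p$, and \eqref{uhl} gives
\[
\Phi(B_{\theta\rr})\le c\theta^{\alpha_0}\Phi(B_\rr)+c\theta^{-n}\sigma^{\min\{1,2/p\}}\eta^p .
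\]
Choose first $\theta$ and then $J$.
\end{proof}

The two regimes are joined by an exit time argument, as in \cite{dm}. Proposition \ref{ns} handles all the scales after the exit, so no summability is needed before it.

\begin{proposition}\label{sing}
There is $\e_4>0$ such that, if $\Xi:=\mathcal C(B_R)+\m(B_R)^{p/(p-1)}\le\e_4$, then $Du$ is continuous on $B_{R/2}$ and $-\dv\partial F(Du)=f$ in $B_{R/2}\cap\{Du\ne0\}$.
\end{proposition}
\begin{proof}
Let $x\in B_{R/2}$ and $p':=p/(p-1)$, and let the index $k$ refer to $B_{\theta^kR/2}(x)$. There is $\chi>0$ such that Proposition \ref{ns} applies on this ball, with $z=z_k$ and $\beta=\e_2|z_k|$, whenever $|z_k|\le1$ and
\begin{equation}\label{exit}
\Phi_k+\m_k^{p'}<\chi|z_k|^p .
\end{equation}
Let $k_*\le\infty$ be the first index at which \eqref{exit} holds. For $k<k_*$ we have $\mathcal C_k\le c_2(\Phi_k+\m_k^{p'})$, where $c_2:=1+1/\chi$. Apply Lemma \ref{sdec} with $\gamma=1/(4c_2)$, and let $\eta^p$ decrease to $\mathcal C_k+(\m_k/\e_3)^{p'}$. As long as this number is less than $\e_3^p$, we obtain
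\[
\Phi_{k+1}\le\tfrac12\Phi_k+c\,\m_k^{p'} .
\]
If $\e_4$ is small, induction shows that this holds for all $k<k_*$, and that $\mathcal C_k\le c\Xi$ for these $k$.

If $k_*<\infty$, comparison with the previous ball gives $|z_{k_*}|^p\le\mathcal C_{k_*}\le c\Xi\le1$. By Proposition \ref{ns}, near $x$ the gradient is continuous, $|Du|^p\le c\Xi$, and the system holds. If $k_*=\infty$, then $\mathcal C_k\to0$ because $\m_k\to0$. By lower semicontinuity, $x$ is then a Lebesgue point of $Du$ with value $0$.

Thus the precise representative of $Du$ exists and satisfies $|Du|^p\le c\Xi$ everywhere in $B_{R/2}$. At a point with $k_*=\infty$, apply this bound with $B_{\theta^kR/2}(x)$ in place of $B_R$ and let $k\to\infty$. This proves continuity at $x$.
\end{proof}

\section{The regular set and proof of Theorem \ref{t1}}\label{rs}

For $a\le M+1$ and $\gamma>0$ we have $H_a(t)\le\gamma+c_\gamma t^p$ and $t^p\le\gamma+c_\gamma H_a(t)$. Use Proposition \ref{sing} when $\mu+|z|$ is small, and Proposition \ref{ns} otherwise. We find $\e=\e(M)>0$ such that the continuity of $Du$ and the system in Theorem \ref{t1} hold in $B_{R/32}$ whenever some minimizing sequence satisfies
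\begin{equation}\label{small}
|z|\le M,\qquad\limsup_j\fint_{B_R}|Du_j-z|^p+\m(B_R)<\e(M).
\end{equation}
Let $\Omega_u$ be the union of all such balls $B_{R/32}$, over all $M$. By Lemma \ref{seq}, it suffices to work in a ball that carries a minimizing sequence $\{u_j\}$.

\subsection{The regular set has full measure}
Along a subsequence, $(1+|Du_j|^p)\,dx$ converges weakly* to a measure $\nu$. For almost every $x_0$ there are a number $\nu_0$ and an affine map $\ell$, with $D\ell=z:=Du(x_0)$, such that
\[
r^{-n}|\nu-\nu_0\mathcal L^n|(B_r(x_0))\to0,\qquad\fint_{B_r(x_0)}\Big|\frac{u-\ell}r\Big|^p\to0\qquad\text{as }r\to0 .
\]
Fix $\gamma\in(0,1/16)$. Apply \eqref{c1} to $v=u_j$, with $\rr=r$, $\delta=\gamma r$, and $\eta\to0$ as $r\to0$. There are at most $c\gamma^{1-n}$ points $x_i$, and they do not depend on $j$. Since $H(t)\le c(1+t^p)$, Rellich's theorem gives
\[
\limsup_je_i\le c\delta^{-n}\nu(\bar B_{8\delta}(x_i))+c\fint_{B_{8\delta}(x_i)}\Big|\frac{u-\ell}\delta\Big|^p .
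\]
For $r$ small, depending on $\gamma$, the right-hand side is at most $c(1+\nu_0)$ for all $i$, with $c$ independent of $\gamma$. Therefore
\[
\limsup_{r\to0}\,\limsup_j\fint_{B_r(x_0)}H(|Du_j-z|)\le c\gamma(1+\nu_0)^\kappa .
\]
As $\gamma$ is arbitrary, \eqref{small} holds on small balls centered at $x_0$. Hence $|\Omega\setminus\Omega_u|=0$.

\subsection{Characterization of the regular set}
Let $q<\kappa p$. The inclusion $\subset$ in \eqref{reg} follows from continuity. The opposite one follows from \eqref{small} once we prove that
\begin{equation}\label{sub}
\limsup_j\fint_{B_r}H(|Du_j-z|)\le c(e+e^\kappa)+cH(\eta)
\end{equation}
whenever $e>\fint_{B_{6r}}H(|Du-z|)$ and $\m(B_{6r})\le h(\eta)$.

Choose $\ell$ with $D\ell=z$ and $(u-\ell)_{B_{6r}}=0$. Let $g$ and $g_j$ be the function $(|Dw|+|w|/r)1_{B_{6r}}$ for $w=u-\ell$ and $w=u_j-u$ respectively. Take $\gamma>0$ so small that $\fint_{B_{6r}}H(\gamma g_j)\le e$ for all $j$. Let $\Gamma_j$ be the sphere given by Lemma \ref{sph} for $g+\gamma g_j$, and let $\chi$ be a cut-off function between $B_{3r}$ and $B_{4r}$.

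We apply Lemma \ref{test} to $E_j:=\chi\Sm_{\Gamma_j}(u_j-\ell)$, with $U$ the ball bounded by $\Gamma_j$. Write $DE_j=X_j+Y_j$, according to $u_j-\ell=(u-\ell)+(u_j-u)$. By Lemma \ref{sph} and \eqref{sp}, $\int\mathfrak K(H(|X_j|))\le cr^n(e+e^\kappa)$, and $H(|Y_j|)$ is bounded in $L^\kappa$. Formula \eqref{ds} and the weak convergence of $u_j$ show that $Y_j\to0$ uniformly at any fixed positive distance from $\Gamma_j$. So $Y_j\to0$ in measure. Since $q/p<\kappa$, we get $\int\mathfrak K(H(|Y_j|))\to0$. This proves \eqref{sub} and completes the proof of Theorem \ref{t1}. \qed

\section{Optimality of the exponents and proof of Theorem \ref{t2}}

Now $n\ge3$, $1<p\le n-1$, $q>\kappa p$ and $f=0$, and we give symbols new meanings where convenient. We write $\jb\xi:=(1+|\xi|^2)^{1/2}$. The letter $J$ denotes a diagonal $n\times n$ matrix with entries $\pm1$. We fix a smooth, convex, nondecreasing function $\phi$ with $\phi=0$ on $(-\infty,0]$ and $\phi(t)=t-\frac12$ for $t\ge1$. Composition with $\phi$ preserves quasiconvexity.

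Since $s<3/2$, we can fix $0<\alpha<1-1/(n-s)$. The number $\beta_0:=(n-1)/p\ge1$ satisfies $q\beta_0>n$ and $\alpha(q-n)>n(1-\beta_0)$. The latter inequality is clear for $q>n$, and for $q\le n$ it follows from $\alpha(q-n)\ge\beta_0(q-n)$. So there are $\beta<\beta_0$ and $\delta>0$ with
\begin{equation}\label{exp}
p\beta<n-1,\qquad(\beta-\alpha)(n-s)>1+\delta,\qquad q\beta>n+\delta,\qquad q\alpha+n(\beta-\alpha)>n+\delta .
\end{equation}
We also fix $p<\sigma<q_1<\min\{q,n\}$ with $nq_1/\sigma<n+\delta$. For a ball $B$, let $\mathcal Y(B)$ be the class of maps $w\in W^{1,p}(B)$ that are locally Lipschitz on $\bar B$ outside a finite set $S\subset B$ and satisfy $|Dw|\le C(1+\dist(\cdot,S)^{-n/\sigma})$ for some $C$.

\subsection{Cutting off quasiconvex functions}
For $\gamma>1$ let $\Theta_\gamma(\xi):=\phi(\jb\xi^\gamma-2^\gamma)$. This function is convex, vanishes for $|\xi|\le1$, and differs from $\jb\xi^\gamma$ by a constant for $|\xi|\ge4$.

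\begin{lemma}\label{cut}
There is a smooth, compactly supported function $0\le\chi\le1$, equal to $1$ for $|\xi|\le1$, with the following property. Let $P$ be smooth, and suppose that $\int P_{\xi_0}(D\varphi)\ge\lambda_0\int|D\varphi|^2$ for all $\xi_0$ and $\varphi\in W_0^{1,\infty}(B_1)$, where $0\le\lambda_0\le1$. If $C$ is large in terms of $\gamma$ and $\|\chi P\|_{C^2}$, then $P^*:=\chi P+C\Theta_\gamma$ satisfies
\[
\int P^*_{\xi_0}(D\varphi)\ge\frac{\lambda_0}c\int(1+|\xi_0|+|D\varphi|)^{\gamma-2}|D\varphi|^2 .
\]
\end{lemma}
\begin{proof}
Put $H(t):=(1+|\xi_0|+t)^{\gamma-2}t^2$. By \eqref{tay}, $|(\chi P)_{\xi_0}(\xi)|\le cH(|\xi|)$. Also $(\Theta_\gamma)_{\xi_0}\ge0$. If $|\xi_0|\ge5$ or $|\xi|\ge20$, Taylor's formula gives $(\Theta_\gamma)_{\xi_0}(\xi)\ge H(|\xi|)/c$. So the claim holds pointwise when $|\xi_0|\ge5$.

Let $|\xi_0|<5$ and $I:=\int_{\{|D\varphi|>20\}}H(|D\varphi|)$. The truncation $\tilde\varphi:=\varphi_{40}$ has $|D\tilde\varphi|\le c_1$, where $c_1$ depends only on the dimensions. The integral of $1+H(|D\varphi|)$ over $\{D\tilde\varphi\ne D\varphi\}$ is at most $cI$. Take $\chi=1$ on $\{|\xi|\le6+c_1\}$. Then
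\[
\int(\chi P)_{\xi_0}(D\varphi)\ge\int P_{\xi_0}(D\tilde\varphi)-cI\ge\frac{\lambda_0}c\int H(|D\varphi|)-cI .
\]
The term $C\int(\Theta_\gamma)_{\xi_0}(D\varphi)\ge CI/c$ absorbs the error.
\end{proof}

Taking $P=-\det$, $\gamma=s$ and $\lambda_0=0$, we obtain a smooth quasiconvex function $g$ on $\R^{n\times n}$ with
\begin{equation}\label{g}
g=-\det\ \text{ on }\{|\xi|\le1\},\qquad|g(\xi)|\le c\min\{|\xi|^n,|\xi|^s\},\qquad g\ge-\chi|\det| .
\end{equation}

\subsection{Point singularities}

\begin{lemma}\label{fun}
There are $m\in\mathbb N$, $c_0\ge1$ and a smooth quasiconvex function $\Psi$ on $\R^{mn\times n}$, with $|\Psi|\le c\jb\cdot^{q_1}$, such that:
\begin{itemize}
\item[(i)] each $z\in\mathcal K:=\{\Psi\le\jb\cdot^{q_1}\}$ has distance at least $\jb z/c_0$ from the matrices of rank at most one;
\item[(ii)] each $z\in\R^{mn\times n}$ is the barycenter of a laminate of finite order, for every atom $A$ of which there is $w\in\mathcal Y(B_1)$ with $w=Ax$ on $\partial B_1$, $\Psi(Dw)\le0$ a.e., and $\fint_{B_1}\jb{Dw}^p\le c_0\jb z^p$.
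\end{itemize}
\end{lemma}
\begin{proof}
Split $z$ into $m$ blocks of size $n\times n$, and let $z^{[k]}$ be the block with index $k$ modulo $m$. For $R\ge2$ put
\[
Q(z):=\sum_{k\ge0}R^{kq_1}g(z^{[k]}/R^k).
\]
Since $s<q_1<n$, \eqref{g} shows that $Q$ is smooth and quasiconvex. The terms that involve a given block $\xi$ add up to at most $c|\xi|^{q_1}$ in modulus, with $c$ independent of $R$ and $m$.

Let $r:=\frac12R^{-\sigma/n}$, with $R$ so large that $r\le1/4$. For $\det J=-1$ set
\[
\psi(x):=c_1r\,(1-|x|)_+\frac{Jx}{\max\{|x|,r\}},
\]
where $c_1=c_1(n)>0$ is so small that $|D\psi|\le1/2$. On $\{r<|x|<1\}$ we have $\det D\psi=(c_1r)^n(|x|^{-1}-1)^{n-1}$.

Given $z$, let $k_0$ be the least integer with $R^{k_0-m}\ge\jb z$. Let $A$ be obtained from $z$ by adding $c_1rR^{k_0}J$ to the block $[k_0]$. As $J$ runs through its $2^n$ values, these matrices are the atoms of a laminate with barycenter $z$. If $\det J=1$, take $w:=Ax$. If $\det J=-1$, put $\rr_k:=2(2r)^{k-k_0}$, and obtain $w$ from $zx$ by adding $R^k\rr_k\psi(x/\rr_k)$ to the block $[k]$, for every $k\ge k_0$. Then $w=Ax$ on $\partial B_1$.

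Consider a point of the annulus $\{\rr_{k+1}/2<|x|<\rr_k/2\}$, where $k\ge k_0$. Only the summands with index at most $k+1$ are nonzero there. For $k+2-m\le j\le k+1$, the block $[j]$ of $Dw$ equals $R^j\xi_j$ up to an error of at most $2R^{k+1-m}$, where
\[
|\xi_j|\le\tfrac12,\qquad\det\xi_k\ge(c_1r)^n,\qquad\det\xi_{k+1}\ge0 .
\]
The same description holds when $\det J=1$, with $k=k_0$. The blocks with $j<k$ contribute at most $cR^{(k-1)q_1}$ to $Q(Dw)$. For $j=k,k+1$ the contribution is $R^{jq_1}(-\det\xi_j+o(1))$, by \eqref{g}. Here $o(1)\to0$ uniformly as $m\to\infty$ with $R$ fixed. Hence
\[
Q(Dw)\le R^{kq_1}\big[-(c_1/2)^nR^{-\sigma}+cR^{-q_1}+o(1)\big].
\]
As $\sigma<q_1$, we can fix $R$ and then $m$ so that the bracket is at most a negative constant. Since $\jb{Dw}\le cR^{k+1}$, we get $Q(Dw)\le-2\gamma\jb{Dw}^{q_1}$ for some $\gamma>0$ independent of $z$. Also $\jb{Dw}\le c\jb z|x|^{-n/\sigma}$, and $p<\sigma$. So (ii) holds for $\Psi:=Q/\gamma+2\jb\cdot^{q_1}$.

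Finally, let $z\in\mathcal K$, and let $d$ be its distance from the matrices of rank at most one. The last inequality in \eqref{g} gives
\[
\gamma\jb z^{q_1}\le-Q(z)\le c\sum_{j=1}^m|z^{[j]}|^{q_1-n}|\det z^{[j]}|\le c|z|^{q_1-1}d ,
\]
which proves (i).
\end{proof}

\subsection{An integrand with flat segments}
Let $N:=2mn+n+1$, and write $Z=(z,\zeta,y)\in\R^{mn\times n}\times\R^{(mn+1)\times n}\times\R^{n\times n}$. Let $\hat z$ be the matrix $z$ with the row $e_n$ appended, so that $|\hat z|=\jb z$.

\begin{lemma}\label{flat}
There is a smooth function $E\approx\jb Z^p$ that satisfies \eqref{F2} with $\mu=1$ and $E(Z)\ge\jb z^p$. Equality holds in the latter when $z\in\mathcal K$, $y=0$ and $\zeta=t\hat z$ with $|t|\le1$.
\end{lemma}
\begin{proof}
Let $\vartheta$ be a smooth function with values in $[0,1]$ that vanishes near the matrices of rank at most one and equals $1$ at distance at least $1/c_0$ from them. For $|\omega|\le1$, the quadratic forms
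\[
P^\omega(\xi):=|\xi|^2-\vartheta(\omega)(\xi\cdot\omega)^2
\]
are nonnegative and satisfy the Legendre-Hadamard condition uniformly. So Lemma \ref{cut} applies with $\gamma=p$ and with the same $\lambda_0>0$ and $C$ for all $\omega$. Put
\[
\rho:=\jb{(z,y)},\qquad S(Z):=\rho^p\,(P^{\hat z/\rho})^*(\zeta/\rho)\ge0,\qquad E:=\rho^p+\e S .
\]
By Lemma \ref{fun}(i), $S$ vanishes at the points listed in the statement. It remains to check \eqref{F2} for small $\e$.

For a suitable constant $C'$ we have $\tilde S:=S+C'\rho^p=C\jb Z^p+S'$. Here $S'$ vanishes for $|\zeta|\ge c\rho$, and $|\partial^iS'|\le c\rho^{p-i}$ for $i\le2$. Fix $Z_0$, with corresponding $\rho_0$ and $\zeta_0$, and let $H:=H_{1+|Z_0|}$. Primes and double primes on $\xi$ or $\varphi$ denote the $(z,y)$-part and the $\zeta$-part. We claim that
\begin{equation}\label{gar}
\int\tilde S_{Z_0}(D\varphi)\ge\frac1c\int H(|D\varphi|)-c\int H_{\rho_0}(|D\varphi'|).
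\end{equation}
Let $K$ be a large constant.

Suppose first that $|\zeta_0|>K\rho_0$. Then $S'=0$ near $Z_0$, so $\tilde S_{Z_0}(\xi)\ge H(|\xi|)/c-|S'(Z_0+\xi)|$. If $|\xi'|\ge\rho_0$, the last term is at most $c|\xi'|^p\le cH_{\rho_0}(|\xi'|)$. If $|\xi'|<\rho_0$, it vanishes unless $|\xi|\ge|\zeta_0|/2$, in which case it is at most $c\rho_0^p\le cK^{-p}H(|\xi|)$. So \eqref{gar} holds once $K$ is fixed large enough.

Suppose next that $|\zeta_0|\le K\rho_0$, so that $H\approx H_{\rho_0}$. Lemma \ref{cut} gives $\int\tilde S_{Z_0}(0,D\varphi'')\ge c^{-1}\int H(|D\varphi''|)$. By \eqref{tay}, $|\tilde S_{Z_0}(\xi)-\tilde S_{Z_0}(0,\xi'')|\le ch_{1+|Z_0|}(|\xi'|+|\xi''|)|\xi'|$. Young's inequality now gives \eqref{gar}.

Finally, $E=(1-\e C')\rho^p+\e\tilde S$. For small $\e$, the strong convexity of $\rho^p$ in $(z,y)$ absorbs the last term of \eqref{gar}.
\end{proof}

\subsection{Proof of Theorem \ref{t2}}

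\emph{Step 1: the integrand.} Fix $J$ with $\det J=-1$. For $\e\in(0,1)$ put $t:=\e^{-\alpha}$, $T:=\e^{-\beta}$ and
\[
\G^\e(y):=\e^{-n-\delta}\big[g(y/T)+(t/T)^ng(Jy/t)\big].
\]
This function is smooth, quasiconvex and bounded below, and it vanishes for $|y|\le t$. Its modulus is at most $c\e^{-n-\delta}\min\{|y/T|^n,|y/T|^s\}$. The ratio of this bound to $|y|^q$, over $|y|\ge t$, is largest at $|y|=t$ or at $|y|=T$. So the last two inequalities in \eqref{exp} give $|\G^\e(y)|\le c\e^\gamma|y|^q$ for some $\gamma>0$. Moreover,
\begin{equation}\label{sink}
\G^\e(y)\le\e^{-n-\delta}\big[-\det(y/T)+c\e^{(\beta-\alpha)(n-s)}\big]\qquad\text{for }|y|\le T .
\end{equation}
Since $s<p$, we can choose $\e_k\le2^{-k}$ recursively so that the corresponding levels satisfy $t_{k+1}\ge T_k$ and
\begin{equation}\label{lac}
\G_k(y):=\sum_{i\le k}\G^{\e_i}(y)\le\max\{|y|,t_{k+1}\}^p\qquad\text{for all }y .
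\end{equation}
The locally finite sum $\G:=\sum_i\G^{\e_i}$ is smooth and quasiconvex, with $|\G(y)|\le c|y|^q$. Define
\[
F(Z):=E(Z)+\phi\big(1+2c_0\phi(\Psi(z))+\G(y)\big)-\tfrac12,\qquad W(z):=\jb z^p+2c_0\phi(\Psi(z)).
\]
Then $F$ is smooth and satisfies \eqref{F1}--\eqref{F3} with $\mu=1$. Also $W\ge c_0\jb\cdot^p$ outside $\mathcal K$, and
\begin{equation}\label{FW}
F(Z)\ge W(z)+\G(y)\ \text{ for all }Z,\qquad F(z,\tau\hat z,0)=W(z)\ \text{ for }z\in\mathcal K,\ |\tau|\le1 .
\end{equation}
Let $G$ be the quasiconvex envelope of $\min\{W,c_0\jb\cdot^p\}$. We write maps into $\R^N$ as $(U,Y)$, where $DU=(z,\zeta)$ and $DY=y$.

Let $b:\R\to[-1,1]$ be measurable. Let $u=(U_b,0)$ be the map whose only nonzero component is the last one of $U_b$, equal to $\int_0^{x_n}b$. Thus $Du=(0,b(x_n)\hat0,0)$. We prove that $u$ is a local minimizer. This suffices, because $b$ can be chosen to take both values $\pm1$ on a set of positive measure in every interval.

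\emph{Step 2: point singularities cost nothing.} We claim that, for every ball $B$,
\begin{equation}\label{nocost}
\bar\F((U,0);B)\le\int_BF(DU,0)\qquad\text{for all }U\in\mathcal Y(B).
\end{equation}
We may assume that the integral is finite. Let $x_i$ be the singular points of $U$. Inside each ball $B_{\e_k}(x_i)$, replace $U$ by a $C\e_k^{-n/\sigma}$-Lipschitz extension of its boundary values. This gives Lipschitz maps $U_k\to U$ in $W^{1,p}(B)$.

Write $x=(x_1,x')$, let $\varkappa(x_1):=\min\{(x_1+2)_+,4\}$, and put
\[
\omega(x):=\varkappa(x_1)\,(2-|x'|)_+\,(1,x').
\]
This map is bounded, Lipschitz and supported in the tube $\{|x'|\le2\}$. Its Jacobian $\varkappa'\varkappa^{n-1}(2-|x'|)_+^n$ is nonnegative, and is at least $1$ on $B_1(0)$. Set
\[
Y_k(x):=c_2T_k\e_k\sum_i\omega\big(O(x-x_i)/\e_k\big).
\]
We choose the rotation $O$ so that the tubes are disjoint for large $k$, and $c_2>0$ so that $|DY_k|\le T_k$. Let $\mathcal U_k$ be the union of the tubes within $B$; then $|\mathcal U_k|\le C\e_k^{n-1}$. By \eqref{sink} and \eqref{lac},
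\[
\G(DY_k)\le T_k^p+c\e_k^{-n-\delta+(\beta-\alpha)(n-s)}-c_2^n\e_k^{-n-\delta}\sum_i1_{B_{\e_k}(x_i)}\qquad\text{on }\mathcal U_k .
\]
On the small balls, the term $2c_0\phi(\Psi)$ is at most $C\e_k^{-nq_1/\sigma}$. For large $k$ it is cancelled by the negative term, since $nq_1/\sigma<n+\delta$. Hence, on $\mathcal U_k$,
\[
F(DU_k,DY_k)\le F(DU,0)+c\big[\jb{DU_k}^p+T_k^p+\e_k^{-n-\delta+(\beta-\alpha)(n-s)}\big].
\]
By the first two inequalities in \eqref{exp}, the integral of the bracket over $\mathcal U_k$ tends to zero, and $Y_k\to0$ in $W^{1,p}(B)$. Outside $\mathcal U_k$ nothing has changed. This proves \eqref{nocost}.

\emph{Step 3: the upper bound.} Define
\[
\hat F(A):=\inf\Big\{\fint_{B_1}F(DU,0):\ U\in\mathcal Y(B_1),\ U=Ax\text{ on }\partial B_1\Big\}\le F(A,0).
\]
Let $U$ be affine on each of finitely many polyhedral pieces of $B$. Almost fill these pieces with finitely many small disjoint balls, and insert in them rescaled, almost optimal maps. We obtain maps in $\mathcal Y(B)$ with the same boundary values that converge to $U$ in $L^p$, and whose energies converge to $\int_B\hat F(DU)$.

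This has two consequences. First, $\hat F$ satisfies the quasiconvexity inequality for piecewise affine test maps. Being locally bounded, it is rank-one convex, hence continuous, and hence quasiconvex. Second, $\bar\F((U,0);B)\le\int_B\hat F(DU)$. Here we use \eqref{nocost} and the weak lower semicontinuity of $\bar\F$, which follows from coercivity by a diagonal argument.

For $|\tau|\le1$, the function $z\mapsto\hat F(z,\tau\hat z)$ is quasiconvex. By \eqref{FW}, it is at most $W$ on $\mathcal K$. It is also at most $c_0\jb z^p$ everywhere. To see this, use rank-one convexity and Lemma \ref{fun}(ii), and test with $U=(w,\tau w,\tau x_n)$, for which $F(DU,0)=\jb{Dw}^p$. So it lies below $\min\{W,c_0\jb\cdot^p\}$, and therefore below $G$. Approximating $b$ by step functions, we conclude that
\begin{equation}\label{up}
\bar\F(u;B)\le G(0)|B| .
\end{equation}

\emph{Step 4: the lower bound.} We have $\G=\G_k$ for $|y|\le t_{k+1}$. So \eqref{FW}, \eqref{lac} and $F\ge0$ give
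\[
F(Z)\ge G(z)+\G_k(y)-c\jb Z^p1_{\{|y|>t_{k+1}\}},
\]
with $c$ independent of $k$. Let $\varphi\in W^{1,p}(B)$ have compact support, and let $u_j\rightharpoonup u+\varphi$ in $W^{1,p}(B)$. After passing to a subsequence, $Du_j$ generates a Young measure $\nu_x$, whose $p$-th moments are integrable over $B$.

The function $G(z)+\G_k(y)$ is quasiconvex, bounded below and of $p$-growth. It therefore satisfies Jensen's inequality with respect to $\nu_x$ for almost every $x$ \cite{kp}. The $z$- and $y$-components of $D(u+\varphi)$ are gradients of maps in $W_0^{1,p}(B)$, and $\G_k(0)=0$. Thus
\[
\liminf_j\int_BF(Du_j)\ge\int_B\int F\,d\nu_x\,dx\ge G(0)|B|-c\int_B\int_{\{|y|>t_{k+1}\}}\jb Z^p\,d\nu_x\,dx .
\]
Letting $k\to\infty$ and recalling \eqref{up}, we get $\bar\F(u+\varphi;B)\ge G(0)|B|\ge\bar\F(u;B)$. So $u$ is a local minimizer.

\emph{Step 5: the singular case.} Let $p<2$. Take a smooth cut-off function $\chi_0\ge0$ that equals $1$ near $Z=0$ and is supported in $\{|Z|<1/c_0\}$. By Lemma \ref{fun}(i), it vanishes when $z\in\mathcal K$. Adding $\e\chi_0(Z)|Z|^p$ to $E$ therefore preserves \eqref{FW} and Steps 2--4.

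The original $F-\lambda_1\jb\cdot^p$ is quasiconvex for some $\lambda_1>0$. For small $\e$, the Hessian of $\lambda_1\jb Z^p+\e\chi_0(Z)|Z|^p$ is at least $|Z|^{p-2}/c$. This gives \eqref{F2} with $\mu=0$. Since $p<2$, the smooth part of $F$ does not affect the limit in \eqref{F3}, which holds after division by $\e p$. The proof is complete. \qed

\end{document}
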